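# The smooth closing lemma in every Hamiltonian isotopy class of a higher genus surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed surface of genus at least two, we prove that a $C^\infty$-generic map in any Hamiltonian isotopy class of area-preserving diffeomorphisms has dense, and in fact equidistributed, periodic orbits. This was known only for rational classes. It answers a question of Edtmair and Hutchings for these surfaces. On the torus, where Herman showed that the statement can fail, we prove that a generic map in any class has either no periodic orbit or equidistributed periodic orbits.

## 1. Introduction

Let $\Sigma$ be a closed connected surface of genus $g$ with area form $\omega$. A *Hamiltonian isotopy class* is a coset $\Phi=f\circ\mathrm{Ham}(\Sigma,\omega)$ in $\mathrm{Diff}(\Sigma,\omega)$, with the $C^\infty$ topology. The form $\omega$ induces a closed 2-form $\omega_f$ on the mapping torus $M_f$. The map $f$ and its class are *rational* if $[\omega_f]$ is a real multiple of an integral class.

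We say that $f$ has *equidistributed periodic orbits* if the normalized area is a weak limit of finite convex combinations of the uniform probability measures on periodic orbits. This implies that the periodic points are dense.

Edtmair and Hutchings [EH, §1.1] ask: **in which Hamiltonian isotopy classes does a $C^\infty$-generic map have dense periodic points?**

### Previously known results

- Asaoka and Irie [AI] proved generic density in the class of the identity.
- Cristofaro-Gardiner, Prasad and Zhang [CPZ] proved it in every rational class. So did Edtmair and Hutchings [EH], combined with [CPPZ]. Prasad [P1] proved generic equidistribution in every rational class. These results cover the sphere. They also give generic statements in the whole group $\mathrm{Diff}(\Sigma,\omega)$, by changing the flux.
- Cardona, Edtmair and Prasad [CEP] recently proved an equidistribution theorem for perturbations of stable hypersurfaces, again assuming rationality.
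- Generic density fails in the class of a Diophantine translation of the torus, by a theorem of Herman (see [EH, Remark 1.2]).

Rational classes are exceptional. For $g\ge2$, the classes of maps isotopic to the identity are parametrized by $H^1(\Sigma;\mathbb R)$, and only countably many are rational.

Much less was known in the other classes. Prasad [P2] and Guihéneuf, Le Calvez and Passeggi [GLP] found infinitely many periodic points when $g\geq 2$ and the flux is a real multiple of a rational class. Le Calvez and Sambarino [LS] proved that homoclinic points are generic in $\mathrm{Diff}(\Sigma,\omega)$, but their final perturbation changes the flux. To my knowledge, generic density was not known in any irrational class. For a general flux it was not even known that a generic map has infinitely many periodic points.

### New results

**Theorem A.** *Let $g\ge2$ and let $\Phi$ be any Hamiltonian isotopy class, in any mapping class. A $C^\infty$-generic $f\in\Phi$ has equidistributed periodic orbits. In particular, its periodic points are dense.*

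**Theorem B.** *Let $g\ge 2$ and let $\Phi$ be any Hamiltonian isotopy class. There is an open and dense set of $f\in\Phi$ with both of the following properties.*

1. *For every nonempty open $U\subset\Sigma$, there are arbitrarily $C^\infty$-small Hamiltonian diffeomorphisms $h$, supported in $U$, such that $f\circ h$ has a periodic point in $U$.*
2. *The map $f$ has a transverse homoclinic point, and hence positive topological entropy.*

**Theorem C.** *In any Hamiltonian isotopy class $\Phi$ of the torus, a $C^\infty$-generic map has either no periodic point or equidistributed periodic orbits. Thus generic density fails in $\Phi$ if and only if $\Phi$ contains a nonempty open set of maps without periodic points.*

We do not determine which torus classes contain such an open set.

### Method

The starting point is an idea of Prasad [P2]. He blows up a contractible fixed point into a disc of chosen area. This rescales the rotation vector to a rational one without changing the dynamics elsewhere, so that periodic Floer homology applies. Caps of chosen area also appear in [PP].

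We blow up several periodic orbits $\gamma_i$, with independent areas $a_i$. This adds $\sum a_i[\gamma_i]$ to the Poincaré dual $C(f)$ of $[\omega_f]$. So $f$ can be made rational whenever $C(f)$ lies in the span of its hyperbolic periodic orbits. The proof has three parts.

- Section 3 shows that this spanning condition gives closing and generic equidistribution.
- Section 4 shows that it holds for generic maps with more than $2g-2$ periodic points.
- Section 5 shows that such maps are dense in every class when $g\ge2$. The perturbation keeps the flux fixed and changes the difference between the actions of two saddles. It is analogous to changing the relative periods of a translation surface.

## 2. Conventions and quoted results

Hamiltonian vector fields are defined by $\iota_{X_H}\omega=dH$, and $\varphi_K$ is the time-one map of a time-dependent Hamiltonian $K$. The flux group of a surface is discrete. Hence $\Phi$ is closed in $\mathrm{Diff}(\Sigma,\omega)$ and is a Baire space, and its elements near $f$ are the maps $f\varphi_K$ with $K$ small.

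For a periodic orbit $\gamma$, write $H(\gamma)=\sum_{x\in\gamma}H(x)$. The orbit is *nondegenerate* if $1$ is not an eigenvalue of the derivative of its first return map. Nondegenerate orbits persist under perturbation. Finitely many periodic orbits can be made nondegenerate, without moving them, by an arbitrarily small Hamiltonian perturbation [P1, Lemma 3.1].

### The asymptotic cycle

Write $M_f=[0,1]\times\Sigma/(1,x)\sim(0,f(x))$. Represent $\alpha\in H^1(M_f;\mathbb Z)$ by a continuous map $\rho:M_f\to\mathbb R/\mathbb Z$. Let $\delta_\rho(x)$ be the increment of a real lift of $\rho$ along $[0,1]\times\{x\}$. A periodic orbit $\gamma$ has a class $[\gamma]\in H_1(M_f;\mathbb R)$. This class and Schwartzman's asymptotic cycle $C(f)\in H_1(M_f;\mathbb R)$ are determined by

$$
\langle\alpha,[\gamma]\rangle=\delta_\rho(\gamma),\qquad \langle\alpha,C(f)\rangle=\int_\Sigma\delta_\rho\,\omega. \tag{1}
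$$

Changing the representative $\rho$ changes $\delta_\rho$ by a coboundary. For smooth $\rho$, the integral equals $\int_{M_f}d\rho\wedge\omega_f$. So $C(f)$ is Poincaré dual to $[\omega_f]$.

### Rational maps

Let $\psi$ be a rational area-preserving diffeomorphism of a closed connected surface $(S,\omega)$.

**(R1) Closing** ([EH, Theorem 1.5] with [CPPZ]). Property 1 of Theorem B holds for $\psi$.

For the next statement, let $H\in C^\infty(S)$ have flow $h_\tau$. Fix $b\in C_c^\infty(0,1)$ with integral $1$. Periodic orbits of $\psi h_\tau$ correspond to closed characteristics of $\omega_\tau=\omega_\psi+\tau\,d(b(t)H\,dt)$ on $M_\psi$.

**(R2) Spectral invariants** ([CPZ]; see [P1, §2.5]). There are integers $d_m\to\infty$, integral 1-cycles $\Theta_m$ in $M_\psi$, and Lipschitz functions $c_m:\mathbb R\to\mathbb R$ with the following properties.

- For each $m$ and $\tau$,
$$c_m(\tau)=\int_W\omega_\psi+\tau\int_\zeta bH\,dt.$$
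Here $\zeta$ is some finite sum of closed characteristics of $\omega_\tau$ with positive integer coefficients, and $W$ is an integral 2-chain with $\partial W=\zeta-\Theta_m$.
- For each $\tau$,
$$\lim_{m\to\infty}\frac{c_m(\tau)-c_m(0)}{d_m}=\tau\,\frac{\int_S H\omega}{\int_S\omega}.$$

These are the nonvanishing, Hofer continuity, spectrality and Weyl law theorems of periodic Floer homology. In the notation of [P1], $c_m(\tau)=c_{\sigma_m}(\tau bH)+\tau\int_{\Theta_m}bH\,dt$.

### Surface dynamics

**(R3) Birkhoff–Sternberg normal form** ([St], [BLW]). Near a hyperbolic fixed point, a smooth area-preserving map has the form

$$(x,y)\mapsto\pm\big(xe^{\chi'(xy)},\,ye^{-\chi'(xy)}\big)$$

in smooth symplectic coordinates, where $\chi$ is smooth, $\chi(0)=0$ and $\chi'(0)>0$. Up to the sign, this is the time-one map of the Hamiltonian $\chi(xy)$.

A *branch* of a hyperbolic periodic point $p$ is a component of $W^s(p)\setminus\{p\}$ or $W^u(p)\setminus\{p\}$. Let $\mathcal G$ be the set of area-preserving diffeomorphisms satisfying:

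- **(G1)** Every periodic point is hyperbolic, or elliptic with eigenvalues that are not roots of unity.
- **(G2)** Stable and unstable manifolds of hyperbolic periodic points meet transversally.
- **(G3)** Every elliptic periodic point has arbitrarily small closed disc neighbourhoods bounded by finitely many arcs of the stable and unstable manifolds of a hyperbolic periodic point.

These conditions are generic by Robinson [Ro] and Zehnder [Ze]. They are obtained by perturbations supported in small discs, and such perturbations are Hamiltonian. Thus $\mathcal G\cap\Phi$ is residual in every class $\Phi$.

**(R4)** (Mather; see [KLN, Corollary 8.9].) For $f\in\mathcal G$, the four branches of a hyperbolic periodic point have the same closure.

**(R5)** ([LS, Propositions 1.3 and 1.5, Theorems 1.4 and 1.6].) Let $g\ge1$ and $f\in\mathcal G$. Then $f$ has at least $2g-2$ periodic points.

- If it has more, then it has hyperbolic periodic points, and each of them has a transverse homoclinic point.
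- If it has exactly $2g-2$ and $g\ge2$, then they are all hyperbolic. Every branch is dense, distinct branches are disjoint, and a power of $f$ is isotopic to the identity.

**(R6)** ([LS, §2.4, Lemmas 2.8 and 2.9], based on [LC].) Let $g\ge2$, and let $F\in\mathcal G$ be isotopic to the identity with exactly $2g-2$ fixed points. Then there are an isotopy from the identity to $F$ fixing $\mathrm{Fix}(F)$, and an oriented topological foliation of $\Sigma\setminus\mathrm{Fix}(F)$, such that:

- The trajectory of each nonfixed point is homotopic in $\Sigma\setminus\mathrm{Fix}(F)$, relative to its ends, to a path that crosses leaves locally from right to left.
- There is a closed leaf, or a simple loop made of finitely many fixed points and coherently oriented leaves.

**(R7)** (Koropecki [Ko].) Suppose a homeomorphism of a closed orientable surface has no wandering points. Then every proper invariant continuum without periodic points is annular. In particular, it has a neighbourhood homeomorphic to an annulus.

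## 3. Blowing up periodic orbits

Fix a class $\Phi$ and put

$$\mathcal S=\big\{f\in\Phi:\ C(f)\in\mathrm{span}_{\mathbb R}\{[\gamma]:\gamma\text{ a hyperbolic periodic orbit of }f\}\big\}.$$

This set is open in $\Phi$. Indeed, a small Hamiltonian isotopy identifies the mapping tori, and this identification preserves $[\omega_f]$ and the classes of any given finite set of continued hyperbolic orbits.

**Proposition 3.1.** *Every $f\in\mathcal S$ has property 1 of Theorem B. A generic $f\in\mathcal S$ has equidistributed periodic orbits.*

We first construct the rational model.

**Lemma 3.2.** *Let $f\in\mathcal S$. There are a finite union $Z$ of hyperbolic periodic orbits, a rational area-preserving diffeomorphism $\hat f$ of a closed surface $(\hat\Sigma,\hat\omega)$, and a continuous map $\pi:\hat\Sigma\to\Sigma$ with $\pi\hat f=f\pi$, such that:*

1. *For $z\in Z$, the set $\pi^{-1}(z)$ is a smooth closed disc, called a cap. Off the caps, $\pi$ is a symplectomorphism onto $\Sigma\setminus Z$.*
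2. *If $E$ is a sufficiently thin closed tubular neighbourhood of the boundaries of the caps, then every periodic orbit of $\hat f$ contained in $E$ is hyperbolic.*

*Proof.* Write $C(f)=\sum r_i[\gamma_i]$ with distinct hyperbolic orbits $\gamma_i$. Choose $a_i>0$ with $r_i+a_i\in\mathbb Z$, and let $Z=\bigcup\gamma_i$.

Take the chart (R3) for the first return map at one point of $\gamma_i$, and transport it by $f$ to the other points. In these charts $f$ is the identity at every step but the last, where it is the normal form.

Put $x=\sqrt{2I}\cos\theta$ and $y=\sqrt{2I}\sin\theta$. Then $\omega=dI\wedge d\theta$ and $\chi(xy)=\chi(I\sin2\theta)$. Both extend smoothly to $I\le0$. At each point of $\gamma_i$, insert the disc $-a_i/2\pi\le I\le0$, with symplectic polar coordinates $(I+a_i/2\pi,\theta)$. It has area $a_i$.

Cut off the Hamiltonian $\chi(I\sin 2\theta)$ by a function of $I$ equal to $1$ for $I\ge-\eta$ and to $0$ for $I\le-2\eta$, with $\eta$ small. Its flow preserves the circle $I=0$. Extend the last step of $f$ by the time-one map of this flow, composed with $\theta\mapsto\theta+\pi$ if the sign in (R3) is negative. Extend the other steps by the identity. This defines $\hat f$. Let $\pi$ collapse the caps. Then property 1 holds.

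Near $I=0$ the flow is

$$\dot I=2I\chi'\cos2\theta,\qquad \dot\theta=-\chi'\sin2\theta,$$

where $\chi'=\chi'(I\sin2\theta)>0$ is constant along trajectories. The return map multiplies $I\cos^2\theta$ by $e^{2\chi'}$ and $I\sin^2\theta$ by $e^{-2\chi'}$. So a periodic orbit in a thin neighbourhood $E$ lies in $I=0$. There it must have $\theta\in\frac\pi2\mathbb Z$, and these points are hyperbolic. This proves property 2.

The map $\pi$ is a homotopy equivalence. By the five lemma, it induces an isomorphism $\pi_*$ on the integral homology of the mapping tori. Since $\delta_{\rho\circ\pi}=\delta_\rho\circ\pi$, formula (1) gives

$$\pi_*C(\hat f)=C(f)+\sum a_i[\gamma_i]=\sum(r_i+a_i)[\gamma_i].$$

This class is integral, so $\hat f$ is rational. ∎

We need perturbations of $\hat f$ that descend to $\Sigma$, and the next lemma provides them. Differentiating spectral invariants along a family is an idea from [Ir] and [P1].

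**Lemma 3.3.** *Let $\psi$ be a rational area-preserving diffeomorphism of a closed connected surface $S$. Let $E\subset S$ be a compact subsurface such that all periodic orbits contained in $E$ are hyperbolic. Let $H\in C^\infty(S)$ be locally constant on $E$, with $\int H\omega>0$ and flow $h_\tau$.*

*Then there are arbitrarily small $\tau\ge0$ and arbitrarily $C^\infty$-small Hamiltonians $K$ vanishing on $[0,1]\times E$ such that $\psi\varphi_Kh_\tau$ has a periodic orbit $\gamma$ with $H(\gamma)>0$.*

*Proof.* Fix $\varepsilon>0$. Let $\mathcal K$ be the Fréchet space of Hamiltonians vanishing on $[0,1]\times E$, and put $\psi_{K,\tau}=\psi\varphi_Kh_\tau$. This map and its derivative agree with those of $\psi$ on $E$.

For integers $k,j\ge1$, consider the following condition on $K$. The map

$$(\tau,x)\mapsto(x,\psi_{K,\tau}^k(x))$$

is transverse to the diagonal at all points with $\tau\in[0,\varepsilon]$ at which the first $k$ points of the orbit of $x$ are pairwise at distance at least $1/j$. By compactness, this condition is open.

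It is also dense. Consider a periodic orbit of the kind just described. If it lies in $E$, it is hyperbolic and transversality already holds. Otherwise it has a point $y\notin E$. Precomposing $\varphi_K$ with Hamiltonian flows supported near $h_\tau(y)$ moves the image of $y$ in any direction, and does not affect the images of the other points of the orbit. By compactness, finitely many such flows give a family that is transverse to the diagonal at all the relevant points. Parametric transversality gives density.

Choose a small $K$ satisfying all these conditions. By Sard's theorem, for almost every $\tau\in[0,\varepsilon]$ all periodic orbits of $\psi_{K,\tau}$ are nondegenerate. By the implicit function theorem, the nondegenerate orbits lie in countably many smooth families $\gamma_\tau$, each defined on an interval.

Suppose that $H(\gamma)\le0$ for every periodic orbit of every $\psi_{K,\tau}$ with $\tau\in[0,\varepsilon]$. Apply (R2) to $\psi\varphi_K$. There are countably many finite sums of the families $\gamma_\tau$, and countably many relative homology classes $W$ for each sum. Hence, over a set of full measure, the graph of $c_m$ is covered by the graphs of countably many smooth functions

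$$a(\tau)=\int_{W_\tau}\omega_{\psi\varphi_K}+\tau\int_{\zeta_\tau}bH\,dt.$$

Since $\zeta_\tau$ is tangent to $\ker\omega_\tau$, its variation contributes nothing to the derivative. So $a'(\tau)=\int_{\zeta_\tau}bH\,dt$. This is a positive combination of numbers $H(\gamma)$, and is therefore nonpositive.

Two locally Lipschitz functions have equal derivatives almost everywhere on the set where they agree. Thus $c_m'\le0$ almost everywhere, and $c_m(\varepsilon)\le c_m(0)$ for all $m$. This contradicts the limit in (R2). ∎

*Proof of Proposition 3.1.* For the first statement, shrink $U$ so that its closure misses $Z$. Apply (R1) to $\hat f$ and $\pi^{-1}(U)$. The perturbation and the periodic orbit descend to $\Sigma$.

For the second statement, fix $H\in C^\infty(\Sigma)$ with $\int H\omega>0$. Let $\mathcal S_H\subset\mathcal S$ be the open set of maps with a nondegenerate periodic orbit $\gamma$ such that $H(\gamma)>0$. We claim that $\mathcal S_H$ is dense in $\mathcal S$.

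Suppose not. Since orbits can be made nondegenerate, there is a nonempty open set $\mathcal U\subset\mathcal S$ such that $H(\gamma)\le0$ for every periodic orbit of every map in $\mathcal U$. Choose $f\in\mathcal U$ and apply Lemma 3.2.

Choose $c>0$ with $\int(H-4c)\omega>0$. Choose a smooth function $v$ such that $H+v\circ f-v$ is constant on each orbit in $Z$. These constants are the orbit averages of $H$, so they are nonpositive. Let $H_1$ be a smooth function, locally constant near $Z$, and uniformly within $c$ of $H-3c+v\circ f-v$. Then

$$\int H_1\omega>0,\qquad H_1<0\ \text{ on }Z.$$

Shrink $\mathcal U$ around $f$ so that $|v\circ f'-v\circ f|\le c$ for $f'\in\mathcal U$. For every periodic orbit $\gamma$ of such an $f'$,

$$H_1(\gamma)\le H(\gamma)-c\,\#\gamma<0. \tag{2}$$

The function $H_1\circ\pi$ is smooth, and is a negative constant on each cap. Cut it off inside the caps, close to their boundaries. This gives a function $\hat H$ such that:

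- $\hat H=H_1\circ\pi$ outside the caps and near their boundaries;
- $\hat H\le0$ on the caps;
- $\int\hat H\hat\omega>0$.

Apply Lemma 3.3 to $\hat f$, $\hat H$ and a thin neighbourhood $E$ of the boundaries of the caps. The perturbed map preserves the union of the caps. So its periodic orbit $\gamma$ with $\hat H(\gamma)>0$ lies outside them.

Since $K$ vanishes on the fixed neighbourhood $E$, its restriction to $\Sigma\setminus Z$ extends by zero to a small smooth Hamiltonian $K_1$ on $\Sigma$. Thus $\gamma$ is a periodic orbit of $f\varphi_{K_1}\varphi_{\tau H_1}\in\mathcal U$ with $H_1(\gamma)>0$. This contradicts (2) and proves the claim.

Now intersect the sets $\mathcal S_H$ over a countable family of smooth functions that is uniformly dense in $\{H\in C^0(\Sigma):\int H\omega>0\}$. Let $f$ belong to this residual subset of $\mathcal S$. Suppose the normalized area were outside the closed convex hull of the periodic measures of $f$. By Hahn–Banach, some continuous function with positive integral would have all its periodic averages below a negative constant. A nearby function $H$ from the countable family would contradict $f\in\mathcal S_H$. ∎

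## 4. Hyperbolic orbits span the asymptotic cycle

**Proposition 4.1.** *Let $g\ge1$, and let $f\in\mathcal G\cap\Phi$ have more than $2g-2$ periodic points. Then $f\in\mathcal S$.*

Fix such an $f$. For hyperbolic periodic points $p,q$, write $p\to q$ if $W^u(p)\cap W^s(q)\ne\emptyset$. This relation is reflexive. It is transitive by (G2) and the inclination lemma. The next lemma uses classical arguments; compare [Ol] and [LS].

**Lemma 4.2.** *Every hyperbolic periodic point $p$ lies in the interior of arbitrarily small rectangles with sides in $W^s(p)$ and $W^u(p)$. The relation $\to$ is symmetric.*

*Proof.* Pass to a power fixing $p$ and its branches. By (R5), two branches $\Gamma^u$ and $\Gamma^s$ of $p$ cross at a point $z$. By the inclination lemma, arcs of these two branches form a grid near $z$. Three unstable arcs and two stable arcs of this grid give a rectangle that misses $p$, has sides in $\Gamma^u$ and $\Gamma^s$, and has interior meeting $\Gamma^u$.

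By (R4), every branch of $p$ enters this rectangle, and so meets its boundary. Hence both stable branches cross $\Gamma^u$, and both unstable branches cross $\Gamma^s$. By the inclination lemma, arcs of $\Gamma^u$ accumulate in $C^1$ on $W^u_{\rm loc}(p)$ from both sides. Likewise, arcs of $\Gamma^s$ accumulate on $W^s_{\rm loc}(p)$ from both sides. These arcs bound the required rectangles.

Suppose $p\to q$ and $p\ne q$. Then $q\in\overline{W^u(p)}=\overline{W^s(p)}$. So $W^s(p)$ enters a small rectangle around $q$ that misses $p$. It must cross an unstable side, which gives $q\to p$. ∎

Call a closed topological disc in $\Sigma$ a *tile* if its boundary is a finite union of compact arcs of stable and unstable manifolds of hyperbolic periodic points. Let $O$ be the union of the interiors of all tiles. It is open and invariant. By Lemma 4.2 and (G3), it contains all periodic points. By invariance, it also contains all their stable and unstable manifolds.

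**Lemma 4.3.** *The set $\Lambda=\Sigma\setminus O$ lies in the interior of a compact subsurface $P$, possibly empty, all of whose components have genus zero.*

*Proof.* Call a component of $\Lambda$ *bad* if it has no neighbourhood of genus zero. Finitely many distinct components have disjoint neighbourhoods, so there are at most $g$ bad components. They are permuted by $f$, so each is invariant under a power of $f$. They are proper continua without periodic points. By (R7), there are none.

Each component of the compact set $\Lambda$ is the intersection of the relatively clopen sets that contain it. So $\Lambda$ has a finite partition into compact sets, each contained in an open set of genus zero. Take disjoint compact smooth neighbourhoods of these pieces inside those open sets. ∎

*Proof of Proposition 4.1.* The span of the hyperbolic orbits is a rational subspace. So it suffices to take $\alpha\in H^1(M_f;\mathbb Z)$ vanishing on all hyperbolic orbits, and to prove $\langle\alpha,C(f)\rangle=0$.

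Represent $\alpha$ by $\rho$, and write $\delta=\delta_\rho$ and $\rho_0=\rho(0,\cdot)$. Define a possibly disconnected $\mathbb Z$-cover of $\Sigma$, its deck transformation $T$, and a lift of $f$ commuting with $T$:

$$\check\Sigma=\{(x,u)\in\Sigma\times\mathbb R:\ u\equiv\rho_0(x)\bmod 1\},$$

$$T(x,u)=(x,u+1),\qquad \check f(x,u)=(f(x),u+\delta(x)).$$

By (1), every lift of a hyperbolic periodic point is periodic for $\check f$. Define $\to$ on these lifts as before. It is again transitive.

**Step 1. If $\check p\to T^m\check p$, then $m=0$.**

Suppose $m\neq0$, and let $\check f^k$ fix $\check p$. A point $\check z\in W^u(\check p)\cap W^s(T^m\check p)$ projects to a transverse homoclinic point $z$ of $f^k$. By the Birkhoff–Smale theorem, for large $N$ the segment $(f^{kj}(z))_{|j|\le N}$ is closely shadowed by a hyperbolic periodic orbit. Its initial point $y$ satisfies $f^{2Nk}(y)=y$. The lift $\check y$ near $\check p$ then satisfies $\check f^{2Nk}(\check y)=T^m\check y$. So $\check y$ is not periodic, a contradiction.

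It follows that $\to$ is an equivalence relation on the lifts. Indeed, if $\check p\to\check q$, Lemma 4.2 gives $\check q\to T^m\check p$ for some $m$, and transitivity forces $m=0$.

Invariant manifolds of inequivalent points are therefore disjoint. The boundary of a lifted tile is connected, so all its arcs belong to a single equivalence class. By Step 1, no class is preserved by a nontrivial power of $T$.

**Step 2. Let $\check O$ be the preimage of $O$. Every component of $\check O$ is periodic under $\check f$, and none is preserved by a nontrivial power of $T$.**

A component containing the interior of a lifted tile also contains its boundary and the invariant manifolds that carry this boundary. So it contains a periodic point of $\check f$. This proves the first assertion.

Suppose a component is preserved by $T^m$ with $m\ne0$. Then there is a chain of lifted tiles $D_0,\dots,D_r=T^mD_0$ in which consecutive interiors meet. The family $\{T^{mj}D_i: j\in\mathbb Z,\ 0\le i\le r\}$ is locally finite. The union of its interiors is connected and lies in a noncompact component of $\check\Sigma$.

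Keep only the members that are maximal for inclusion. This subfamily is $T^m$-invariant and has the same union of interiors.

Two closed discs with disjoint boundaries and overlapping interiors are nested, unless each contains the boundary of the other in its interior. In that case their union is a compact component of the surface, which is impossible here. So maximal tiles with overlapping interiors have intersecting boundaries. By connectedness, all the maximal tiles belong to one equivalence class. This class is preserved by $T^m$, a contradiction.

In particular, the cover is trivial over $O$.

**Step 3. The Birkhoff sums $\delta_j=\sum_{0\le i<j}\delta\circ f^i$ are uniformly bounded along the multiples of some integer $k$.**

Take $P$ from Lemma 4.3. Its boundary lies in $O$ and generates $H_1(P;\mathbb Z)$. So the cover is trivial over $P$, and $\rho_0$ has a continuous real lift $v$ on $P$. This function is bounded.

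The compact set $\Sigma\setminus\operatorname{int}P$ is nonempty and lies in $O$. Let $O'$ be the union of the components of $O$ that meet it, together with their iterates. By Step 2, the invariant open set $O'$ has finitely many components.

Choose one sheet of the cover over each of them. The union of these sheets is the graph of a continuous real lift $w$ of $\rho_0$ on $O'$. Choose $k\geq1$ so that $\check f^k$ preserves each of these sheets. Then

$$\delta_j=w\circ f^j-w\quad\text{on }O',\qquad j\in k\mathbb N. \tag{3}$$

We check that $w$ is bounded. It is bounded on the compact set $\Sigma\setminus\operatorname{int}P$. On $O'\cap P$, the function $w-v$ is continuous and integer-valued. A point of $O'\cap P$ either lies in one of the finitely many components of $O'$ contained in $P$, or can be joined to $\partial P$ by a path in $O'\cap P$. So $w-v$ is bounded on $O'\cap P$, and hence $w$ is bounded on $O'$.

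By (3) and continuity, $|\delta_j|\le2\sup|w|$ on $\overline{O'}$ for $j\in k\mathbb N$.

The set $Y=\Sigma\setminus O'$ is invariant and contained in $P$. On $Y$, the function $\delta_j-(v\circ f^j-v)$ is continuous and integer-valued. Every point of $Y$ is joined by a path in $Y$ to a point of $\overline{O'}$: follow any path towards $O'$ until it first meets $\overline{O'}$. Therefore

$$|\delta_j|\le2\sup|w|+4\sup|v|\quad\text{on }\Sigma,\qquad j\in k\mathbb N.$$

Finally, $\int\delta_j\,\omega=j\int\delta\,\omega$. Letting $j\to\infty$ gives $\langle\alpha,C(f)\rangle=\int\delta\,\omega=0$. ∎

## 5. Creating periodic points without changing the flux

**Proposition 5.1.** *Let $g\ge2$. In every class $\Phi$, the maps with more than $2g-2$ nondegenerate periodic points are dense.*

Throughout this section, suppose for contradiction that a nonempty open set $\mathcal U\subset\Phi$ contains no such map. Put $n=2g-2$.

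### 5.1. Reductions

Since finitely many orbits can be made nondegenerate, every map in $\mathcal U$ has at most $n$ periodic points. Choose $f\in\mathcal U\cap\mathcal G$. By (R5), it has exactly $n$, all hyperbolic. After shrinking $\mathcal U$ around $f$, the same holds for every map in $\mathcal U$.

No map in $\mathcal U$ has a stable branch meeting an unstable branch. Otherwise, a small Hamiltonian rotation about an intersection point would make that intersection transverse. It would then persist for some element of $\mathcal U\cap\mathcal G$, contrary to (R5).

It follows that $\mathcal U\subset\mathcal G$. So for **every** map in $\mathcal U$, the branches are dense and pairwise disjoint.

Choose $q\geq1$ so that $F=f^q$ is isotopic to the identity. Its Lefschetz number is $-n$. So $F$ fixes all $n$ periodic points and has positive eigenvalues at each. By (R6), its natural lift $\tilde F$ to the universal cover $\tilde\Sigma$ fixes all their lifts. This lift commutes with the deck group.

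**Lemma 5.2.** *The map $f$ has at least two periodic orbits.*

*Proof.* By Nielsen's theorem, $f$ is isotopic to an orientation-preserving map $\vartheta$ of finite order. The Lefschetz number of $f^k$ equals $-n$ if $\vartheta^k=\mathrm{id}$, and equals $\#\mathrm{Fix}(\vartheta^k)$ otherwise.

Suppose $f$ has a single periodic orbit, necessarily of period $n$. Then $\vartheta^k$ has no fixed point unless $n$ divides $k$.

If the eigenvalues of the orbit are positive, then $\vartheta^n=\mathrm{id}$, and $\vartheta$ generates a free action of order $n$. The quotient is a closed orientable surface of Euler characteristic $-1$. This is impossible.

If the eigenvalues are negative, then $\vartheta$ has order $2n$, and $\vartheta^n$ has exactly $n$ fixed points. These points form one orbit of $\vartheta$. So $\Sigma\to\Sigma/\langle\vartheta\rangle$ is a cyclic cover with exactly one branch value. This is also impossible, because a small loop around that value is null-homologous in its complement. ∎

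For an oriented properly embedded line $\ell\subset\tilde\Sigma$, let $L(\ell)$ and $R(\ell)$ be its open left and right sides. It is a *Brouwer line* if $\tilde F(\overline{L(\ell)})\subset L(\ell)$.

Le Calvez and Sambarino study these maps using the loop in (R6). That loop may contain fixed points. We need one that survives perturbation.

**Lemma 5.3.** *There is a smooth oriented essential simple loop $\kappa\subset\Sigma$ whose lifts are Brouwer lines for $\tilde F$, and for the natural lifts of all maps sufficiently close to $F$.*

*Proof.* Let $\lambda$ be the loop from (R6). Pass to the cover of $\Sigma$ associated with the subgroup generated by $\lambda$. This is a plane or an open annulus. Let $G$ be the lift of $F$ obtained by lifting the isotopy.

The loop lifts to a simple loop $\lambda_1$, with left and right sides $L$ and $R$. Let $J$ be the finite set of fixed points of $G$ on $\lambda_1$. The transverse paths in (R6) cross $\lambda_1$ only from right to left. Hence

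$$G(\overline L\setminus J)\subset L,\qquad G^{-1}(\overline R\setminus J)\subset R. \tag{4}$$

If one side were a relatively compact disc, this would contradict area preservation. So $\lambda$ is essential and the cover is an annulus. Fix a relatively compact open annular neighbourhood $N$ of $\lambda_1$ that embeds in $\Sigma$.

Let $p\in J$. Suppose $W^s(p)$ meets $L$. The forward iterates of a small transverse arc at a point of $W^s(p)\cap L$ stay in $L$ and accumulate on all of $W^u(p)$. So $W^u(p)\subset\overline L$, and (4) gives $W^u(p)\setminus\{p\}\subset L$. Call such a point *positive*. Otherwise $W^s(p)\subset\overline R$, and (4) gives $W^s(p)\setminus\{p\}\subset R$. Call such a point *negative*.

At a positive point, take a box $N_p=\{|x|\le a,\ |y|\le\eta\}$ in the chart (R3), with $a$ small and $\eta\ll a$. The part of $G(N_p)$ outside $\operatorname{int}N_p$ is close to a compact subset of $W^u(p)\setminus\{p\}$. So

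$$G(N_p)\subset\operatorname{int}N_p\cup L.$$

At a negative point, similarly take a box with $G^{-1}(N_p)\subset\operatorname{int}N_p\cup R$. Make the sets $G^{-1}(N_p)\cup N_p\cup G(N_p)$ pairwise disjoint and contained in $N$. Put

$$Q=\Big(\overline L\setminus\bigcup_{p\text{ negative}}\operatorname{int}N_p\Big)\cup\bigcup_{p\text{ positive}}N_p.$$

For negative $p$, the set $G^{-1}(N_p)$ misses $Q$. So $G(Q)$ misses the negative boxes. Also, $G(Q)$ lies in the union of $L$ and the interiors of the positive boxes. Thus $G(Q)\subset\operatorname{int}Q$.

Choose a closed smooth domain $Q_1\subset Q$ whose interior contains $G(Q)\cup(\overline L\setminus N)$. Its boundary is compact and lies in $N$. Its unique unbounded component $Q_2$ satisfies $G(Q_2)\subset\operatorname{int}Q_2$.

Let $V$ be the unbounded component of the complement of $Q_2$. The set $G^{-1}(\overline V)$ is connected, unbounded and disjoint from $Q_2$, so it lies in $V$. The boundary of $V$ is a single essential smooth loop in $N$. Let $\kappa$ be its projection, oriented with $V$ on the right.

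The lifts of $\kappa$ are Brouwer lines. Since $\partial V$ is compact, the inclusion $G^{-1}(\overline V)\subset V$ persists under small perturbations of $F$. ∎

### 5.2. Branches crossing a Brouwer line

Shrink $\mathcal U$ so that Lemma 5.3 applies to the $q$-th power of each of its elements. The results of this subsection then hold for all those powers. We state them for $F$.

For a lift $\ell$ of $\kappa$, put

$$L_\infty=\bigcap_{j\in\mathbb Z}\tilde F^j(\overline{L(\ell)}),\qquad R_\infty=\bigcap_{j\in\mathbb Z}\tilde F^j(\overline{R(\ell)}),\qquad B(\ell)=\tilde\Sigma\setminus(L_\infty\cup R_\infty).$$

The sets $L_\infty\subset L(\ell)$ and $R_\infty\subset R(\ell)$ are closed, disjoint and invariant. The open set $B(\ell)$ is the union of the iterates of the closed strip between $\ell$ and $\tilde F(\ell)$. So it is a plane, and $B(\ell)/\tilde F$ is an open annulus with an induced area form.

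Each lifted branch is an injectively immersed line on which $\tilde F$ acts as a translation. We call the fixed point to which it belongs its *base point*.

**Lemma 5.4.** *For a lifted unstable branch $\Gamma$ with base point $p$, the following are equivalent:*

1. *$\Gamma$ meets $B(\ell)$;*
2. *$p\in R(\ell)$ and $\Gamma$ meets $L(\ell)$;*
3. *$\Gamma\subset B(\ell)$.*

*Proof.* Write $B=B(\ell)$. A point lies in $B$ exactly when its orbit meets both sides of $\ell$. Its orbit then passes from $R(\ell)$ to $L(\ell)$. Since $\ell$ contains no fixed point, 1 and 2 are equivalent. Clearly 3 implies 1.

Assume 1. Then $p\in R_\infty$. All points of $\Gamma$ converge to $p$ in backward time, so $\Gamma$ misses the closed invariant set $L_\infty$. Symmetrically, a lifted stable branch that meets $B$ has its base point in $L_\infty$ and misses $R_\infty$.

Suppose $\Gamma$ meets $R_\infty$. The set $\Gamma\cap R_\infty$ is closed in the line $\Gamma$ and invariant under translation. So there is a compact arc $\sigma\subset\Gamma$ with interior in $B$ and ends in $R_\infty$. Its interior is properly embedded in the plane $B$, and separates $B$.

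By compactness, $\sigma\subset\tilde F^j(R(\ell))$ for some $j$. The connected set $B\cap\tilde F^j(\overline{L(\ell)})$ misses $\sigma$. So one component $\Delta$ of $B\setminus\sigma$ is contained in $\tilde F^j(R(\ell))$. Its closure misses $L_\infty$, and its frontier lies in $\sigma\cup R_\infty$.

Stable branches are dense, so some lifted stable branch meets $\Delta$. Its base point lies in $L_\infty$, so the branch must meet the frontier of $\Delta$. But it misses both $R_\infty$ and the unstable arc $\sigma$. This contradiction proves 3. ∎

Let $X(\Gamma)$ be the set of lifts $\ell$ of $\kappa$ for which these conditions hold.

**Lemma 5.5.** *The set $X(\Gamma)$ is infinite, and the half-planes $L(\ell)$ with $\ell\in X(\Gamma)$ are totally ordered by inclusion. If $\Gamma_s$ is the continuation of $\Gamma$ along a smooth path in $\mathcal U$, then $X(\Gamma_s)$ does not depend on $s$.*

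*Proof.* As $\ell$ ranges over the lifts of $\kappa$, the open strips between $\ell$ and $\tilde F(\ell)$ all project onto the same nonempty open set in $\Sigma$. Their union is the full preimage of that set. The projection of $\Gamma$ is dense in it.

The branch $\Gamma$ meets the strip of $\ell$ only if $\ell\in X(\Gamma)$. In that case, a compact fundamental arc of $\Gamma$ lies in $B(\ell)$, and only finitely many of its iterates meet the strip. Finitely many compact smooth arcs cannot be dense in an open set. So $X(\Gamma)$ is infinite.

Distinct lines $\ell,\ell'\in X(\Gamma)$ are disjoint, since $\kappa$ is simple. Their right sides share the base point $p$. Their left sides share the large forward iterates of any point of $\Gamma$. Hence their left sides are nested.

For fixed $\ell$, the condition $\ell\in X(\Gamma_s)$ is open in $s$, by Lemma 5.4(2). We show that it is closed. Suppose $\ell\in X(\Gamma_{s_j})$ and $s_j\to s$. The base point $p_s$ lies in $R(\ell)$, since it cannot lie on $\ell$.

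The lifts of $\kappa$ form a locally finite family, so only finitely many separate $p_s$ from $\ell$. Choose $\ell'\in X(\Gamma_s)$ different from these and from $\ell$. For large $j$, both $\ell$ and $\ell'$ belong to $X(\Gamma_{s_j})$, so their left sides are nested. If $L(\ell)\subset L(\ell')$, then $\ell'$ would separate $p_s$ from $\ell$. So $L(\ell')\subset L(\ell)$. Thus $\Gamma_s$ meets $L(\ell)$, and $\ell\in X(\Gamma_s)$. ∎

Choose a primitive $\beta$ of the area form on $\tilde\Sigma$, and a function $A$ with

$$\tilde F^*\beta-\beta=dA.$$

The value of $A$ at a fixed point is its *action*.

**Lemma 5.6.** *Fix a lift $\ell$ of $\kappa$.*

1. *The base points of two distinct lifted unstable branches in $B(\ell)$ have different actions.*
2. *Let $p_1\neq p_2$ be fixed points of $F$, and let $\varepsilon>0$. There are lifted unstable branches in $B(\ell)$, based at lifts $\tilde p_1$ of $p_1$ and $\tilde p_2$ of $p_2$, with $|A(\tilde p_1)-A(\tilde p_2)|<\varepsilon$.*

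*Proof.* Let $\Gamma,\Gamma'\subset B(\ell)$ be distinct lifted unstable branches with base points $p,p'$. They project to disjoint essential smooth circles in the annulus $B(\ell)/\tilde F$. We claim that

$$\text{the area between these circles equals }|A(p)-A(p')|. \tag{5}$$

For $z\in\Gamma$, integration along $\Gamma$ gives

$$\int_z^{\tilde Fz}\beta=\int_p^z(\tilde F^*\beta-\beta)=A(z)-A(p).$$

The same formula holds on $\Gamma'$. Cut the compact annulus between the circles along an arc, and lift this arc to an arc $\sigma$ from $z\in\Gamma$ to $z'\in\Gamma'$. The cut annulus lifts to a quadrilateral with sides $\sigma$, $[z',\tilde Fz']$, $\tilde F\sigma$ and $[z,\tilde Fz]$. The integral of $\beta$ around it is

$$-\big(A(z')-A(z)\big)+\big(A(z')-A(p')\big)-\big(A(z)-A(p)\big)=A(p)-A(p').$$

Stokes' theorem gives (5). The area is positive, which proves part 1.

Say that a circle has *type $i$* if it comes from a lifted unstable branch of $p_i$. By density of the branches and Lemma 5.4, the circles of each type have dense union in $B(\ell)/\tilde F$. Distinct circles are disjoint.

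A compact annulus bounded by two circles of type 1 therefore contains infinitely many circles of type 1. Two of them bound an annulus of area less than $\varepsilon$, and a circle of type 2 lies between these two. Now (5) gives part 2. ∎

### 5.3. Proof of Proposition 5.1

By Lemma 5.2, there are periodic points $p_1,p_2$ on different orbits of $f$. Choose $H\in C^\infty(\Sigma)$ equal to $1$ near the orbit of $p_1$ and to $0$ near all other periodic points. Let $h_s$ be its flow, and put

$$f_s=fh_s,\qquad F_s=f_s^q.$$

Choose $\varepsilon>0$ so that $f_s\in\mathcal U$ for $|s|\le\varepsilon$. The periodic points do not depend on $s$.

The vector field $Y_s=(DF_s)^{-1}\partial_sF_s$ has Hamiltonian

$$K_s=\sum_{j=0}^{q-1}H\circ f_s^j.$$

This function equals $q$ near $p_1$ and $0$ near $p_2$. On the universal cover, Cartan's formula gives

$$\partial_s\tilde F_s^*\beta=d\big((\tilde F_s^*\beta)(Y_s)+K_s\big).$$

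So we may take the action function of $\tilde F_s$ to be

$$A_s=A_0+\int_0^s\big((\tilde F_t^*\beta)(Y_t)+K_t\big)\,dt.$$

The field $Y_t$ vanishes at the periodic points. Hence, for all lifts $\tilde p_1$ and $\tilde p_2$,

$$A_s(\tilde p_1)-A_s(\tilde p_2)=A_0(\tilde p_1)-A_0(\tilde p_2)+qs. \tag{6}$$

Fix a lift $\ell$ of $\kappa$. At $s=0$, Lemma 5.6(2) gives two lifted unstable branches in $B(\ell)$ whose base points $\tilde p_1,\tilde p_2$ have actions differing by less than $\varepsilon$. By Lemma 5.5, their continuations lie in the set $B(\ell)$ of $F_s$ for all $|s|\le\varepsilon$. By Lemma 5.6(1), the left side of (6) never vanishes on this interval. But the right side vanishes for some $|s|<\varepsilon/q$. This contradiction proves the proposition. ∎

## 6. Proofs of the theorems

Let $g\ge1$, and let $\mathcal O\subset\Phi$ be the open set of maps with more than $2g-2$ nondegenerate periodic points. By Proposition 4.1, $\mathcal O\cap\mathcal G\subset\mathcal S$. So $\mathcal S\cap\mathcal O$ is open and dense in $\mathcal O$.

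Suppose $g\ge2$. By Proposition 5.1, $\mathcal O$ is dense, so $\mathcal S$ is open and dense in $\Phi$. Proposition 3.1 now gives Theorem A and property 1 of Theorem B. By (R5), every map in the dense set $\mathcal O\cap\mathcal G$ has a transverse homoclinic point. This is an open condition, which gives property 2 of Theorem B.

Suppose $g=1$. A map with a periodic point lies in $\overline{\mathcal O}$, since its orbit can be made nondegenerate. So the maps in $\Phi\setminus\overline{\mathcal O}$ have no periodic points. The set $\mathcal S\cup(\Phi\setminus\overline{\mathcal O})$ is open and dense in $\Phi$, and Proposition 3.1 gives Theorem C. ∎
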